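\documentclass[10pt,reqno]{amsart}
\usepackage[a4paper,margin=30mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newcommand{\Rr}{\mathbb{R}}
\newcommand{\Ee}{\mathbb{E}}
\newcommand{\Ll}{\mathcal{L}}
\newcommand{\Ff}{\mathcal{F}}
\renewcommand{\div}{\operatorname{div}}
\DeclareMathOperator*{\esssup}{ess\,sup}
\DeclareMathOperator*{\essinf}{ess\,inf}
\DeclareMathOperator*{\essosc}{ess\,osc}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{hyp}{Assumption}
\newtheorem{problem}{Problem}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Bellman systems with one-sided bounds]{On the existence of smooth solutions for Bellman systems with one-sided bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

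\begin{abstract}
Nash equilibria of stochastic differential games solve parabolic systems with quadratic growth in the gradient. Here, we consider systems that obey one-sided bounds in a positively spanning family of directions. These bounds give a maximum principle, but the known results on smooth solutions also require a triangular structure, which many games lack. We remove this requirement for any dimension, any number of players, and data of any size. We also prove uniqueness among all bounded solutions of the associated backward stochastic equation and a gradient bound that is independent of the dimension. Our main tool adapts a weighted estimate of Evangelista and Gomes for mean-field games with congestion.
\end{abstract}

\maketitle

\section{Introduction}

Stochastic differential games describe finitely many rational players who steer a common noisy state. Their Nash equilibria are determined by a Bellman system, which has one Hamilton--Jacobi equation for each player. When the costs are quadratic in the controls, these equations are coupled through terms that are quadratic in the gradients. This growth is critical and, unlike a single equation, a system of this kind can develop singularities. Thus, it is a basic question which games have smooth equilibria.

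Here, we examine this question for the following problem.

\begin{problem}\label{P1}
Given $T>0$, a diffusion matrix $A$, a nonlinearity $f$, and a terminal cost $g$, find a continuous function $u:[0,T]\times\Rr^d\to\Rr^N$, with $u$ and $Du$ bounded and $u\in W^{2,1}_p((0,T)\times B_R)$ for all finite $p$ and $R$, such that
\begin{equation}\label{sys}
\begin{cases}
-u^i_t-A(t,x,u):D^2u^i=f^i(t,x,u,Du),\qquad 1\le i\le N,\\
u(T,\cdot)=g.
\end{cases}
\end{equation}
\end{problem}

We first explain where \eqref{sys} comes from. Each of $N$ players chooses a bounded, progressively measurable control, $\alpha^i$, with values in $\Rr^m$. The state solves $dX_t=b(X_t,\alpha_t)\,dt+\sqrt2\,dW_t$ in the weak sense given by Girsanov's theorem, and player $i$ minimizes
\[
\mathcal J^i(\alpha)=\Ee^\alpha\Big[\int_0^TL^i(X_t,\alpha_t)\,dt+g^i(X_T)\Big].
\]
Let $z\in\Rr^{N\times d}$ have rows $z^i$. We call $\hat\alpha(x,z)$ a Nash map if each $\hat\alpha^i$ minimizes $L^i+z^i\cdot b$ when the other controls are fixed at $\hat\alpha^j$. The value functions then solve \eqref{sys} with $A=I$ and
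\begin{equation}\label{gamef}
f^i(x,z)=L^i(x,\hat\alpha(x,z))+z^i\cdot b(x,\hat\alpha(x,z)).
\end{equation}
A model case is
\begin{equation}\label{example}
b=\sum_j\alpha^j,\qquad L^i=\frac12|\alpha^i|^2+\sum_{j\ne i}\alpha^i\cdot\Theta_{ij}\alpha^j+V^i(x),
\end{equation}
where the $V^i$ are bounded and continuous and the quadratic part of $\sum_iL^i$ is nonnegative. For instance, the $d\times d$ matrices $\Theta_{ij}$ can be arbitrarily large if $\Theta_{ji}=-\Theta_{ij}^T$; that is, if the interactions are transfers between players.

When $A$ does not depend on $u$, \eqref{sys} also corresponds to the backward stochastic differential equation (BSDE)
\begin{equation}\label{bsde}
Y_t=g(X_T)+\int_t^Tf(s,X_s,Y_s,Z_s)\,ds-\int_t^TZ_s\,dX_s,\qquad dX_t=\sqrt{2A(t,X_t)}\,dW_t,
\end{equation}
with $X_0$ a given point. A solution is a progressively measurable pair $(Y,Z)$ with $Y$ continuous and $\int_0^T|Z|^2dt<\infty$ almost surely.

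Suppose that every player can keep their running cost bounded by staying idle and that the total running cost is bounded from below. Then, as we show in Section \ref{assp}, \eqref{gamef} satisfies the one-sided bounds
\begin{equation}\label{one}
e_k\cdot f(t,x,y,z)\le K\big(1+|y|+|e_k^Tz|\,|z|\big),\qquad 1\le k\le n,
\end{equation}
for vectors $e_k$ that positively span $\Rr^N$. These bounds give a maximum principle. The problem that we settle is whether they also give smooth solutions.

The solvability of quadratic systems of BSDEs was raised by Peng \cite{Peng}. Quadratic growth alone is not enough, as the examples in \cite{CDY} and \cite{FdR} show. Small data were treated in \cite{Tev}. For large data, the parabolic theory relies on the condition of Bensoussan and Frehse \cite{BF}: after a linear change of the unknown,
\begin{equation}\label{tri}
|f^i|\le K|z^i|\,|z|+K\sum_{j<i}|z^j|^2+o(|z|^2)\qquad\text{as }|z|\to\infty.
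\end{equation}
Xing and \v Zitkovi\'c \cite{XZ} gave an abstract criterion in terms of Lyapunov functions. From it, they deduced existence, for rougher data than ours, when both \eqref{tri} and a version of \eqref{one} hold. There, \eqref{one} is called (wAB) and serves only to bound $u$. Jackson \cite{J} allowed $A$ to depend on $u$, again under \eqref{tri}. For related classes of BSDEs, see \cite{HR}, \cite{HT}, and \cite{JZ}.

In general, \eqref{example} violates \eqref{tri}. For games of this type, regularity in the stationary two-dimensional case was obtained in \cite{BFV}. Weak solutions in any dimension were constructed in \cite{BuF} and, including the time-dependent case, in \cite{BBF}. The result closest to ours is that of Beck, Bul\'i\v cek, and Frehse \cite{BeBF}, who used a blow-up method to prove H\"older continuity for stationary systems in divergence form in every dimension. To the best of our knowledge, the time-dependent problem has remained open.

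Our starting point is an estimate of Evangelista and Gomes \cite{EG} for stationary mean-field games with congestion. To bound negative powers of the density, $m$, they work with the product $(\Lambda+1-u)m^{-r}$, where $\Lambda=\|u\|_{L^\infty}$. The weight is comparable to $1$, but its equation supplies a coercive gradient term that absorbs the drift acting on $m$. We use such a product pointwise. We replace $m$ with the distance from $u$ to a face of a polytope that contains its values, we replace $u$ in the weight with a convex function of $u$, and we take a small positive exponent. The product is then a supersolution of an equation with no drift.

We also borrow the iterated exponentials of \cite{BF} and Caffarelli's idea \cite{Caf} of shrinking the range of $u$ with the weak Harnack inequality. The probabilistic counterpart of our weighted estimates is the theory of BMO changes of measure \cite{Kaz}, which was used in \cite{J} to prove H\"older estimates under \eqref{tri}.

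Our results are the following; the assumptions are in Section \ref{assp}.

\begin{theorem}\label{main}
Under Assumptions \ref{Aell}--\ref{Aone}, Problem \ref{P1} has a solution, $u$. If $A$ and $f$ are $C^\infty$, so is $u$ for $t<T$. If Assumption \ref{Alip} also holds, then $u$ is unique, and $(u(t,X_t),Du(t,X_t))$ is the only solution of \eqref{bsde} with bounded $Y$.
\end{theorem}

\begin{theorem}\label{dimfree}
Let $A=I$ and let Assumptions \ref{Adata} and \ref{Aone} hold. Then, every solution of Problem \ref{P1} satisfies
\[
|Du(t,x)|\le\frac{C}{\min\{1,\sqrt{T-t}\}},
\]
where $C$ depends only on $K$, $T$, $\|g\|_{L^\infty}$, and the vectors $e_k$. In particular, $C$ does not depend on $d$.
\end{theorem}

\begin{corollary}\label{nash}
Let $g\in W^{2,\infty}(\Rr^d)$ and let Assumption \ref{Agame} hold. Then, the game has a Nash equilibrium given by a bounded continuous feedback. This applies to \eqref{example} for all $d$ and $N$.
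\end{corollary}

Our results concern Markovian data, and our constants depend on the number of players. We make no claim about path-dependent terminal conditions.

The paper is organized as follows. Section \ref{assp} contains the assumptions and the example. In Section \ref{prelim}, we bound $u$ and construct the weight. The central estimate is in Section \ref{lower}. There, we deduce a H\"older estimate for measurable coefficients under a condition that contains both \eqref{one} and \eqref{tri}. In Section \ref{impreg}, we bound the gradient and prove Theorem \ref{dimfree}. Theorem \ref{main} and Corollary \ref{nash} are proved in Section \ref{final}.

\section{Main assumptions}\label{assp}

All norms of vectors and matrices are Euclidean. For $e\in\Rr^N$, we write $e^Tz=\sum_ie^iz^i\in\Rr^d$.

\begin{hyp}\label{Aell}
The matrix $A(t,x,y)$ is symmetric, and $\lambda I\le A\le\lambda^{-1}I$ for some $\lambda\in(0,1]$. Moreover, $A$ is uniformly continuous on the sets where $y$ is bounded.
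\end{hyp}

\begin{hyp}\label{Adata}
The function $f(t,x,y,z)$ is Borel measurable and is continuous in $(y,z)$, and $g\in W^{2,\infty}(\Rr^d)$.
\end{hyp}

The next assumption is our only structural condition.

\begin{hyp}\label{Aone}
The bounds \eqref{one} hold for some $K\ge1$ and some vectors $e_1,\dots,e_n$ that span $\Rr^N$ and satisfy $|e_k|\le1$ and $\sum_ke_k=0$.
\end{hyp}

Any positively spanning family takes this form after we multiply its vectors by suitable positive numbers. If $e_k\cdot y\le0$ for all $k$, then all these numbers vanish, and $y=0$. Hence, there is $c_0\in(0,1]$ such that
\begin{equation}\label{span}
\max_ke_k\cdot y\ge c_0|y|\qquad\text{and}\qquad\sum_k|e_k^Tz|^2\ge c_0^2|z|^2;
\end{equation}
the second inequality follows from the first, applied to each column of $z$. In particular, Assumption \ref{Aone} gives the quadratic bound
\begin{equation}\label{quad}
c_0|f(t,x,y,z)|\le K(1+|y|+|z|^2).
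\end{equation}

\begin{remark}
Directions that merely span $\Rr^N$ do not give a modulus of continuity. In $\Rr^3$, let $U=(1+|x|^2)^{-1/2}$ and $u=(U(x),U(x-x_0))$ with $x_0\neq0$. Because $-\Delta U=3U^5$ and $|Du|^2\ge cU^4$, we have $0\le-\Delta u^i\le K|Du|^2$. Thus, the growth is quadratic and the one-sided bounds hold in the directions $(-1,0)$ and $(0,-1)$. The bounded functions $u(x/\rho)$ satisfy the same inequalities, but they are not equicontinuous as $\rho\to0$.
\end{remark}

We use the following assumption only for uniqueness.

\begin{hyp}\label{Alip}
The matrix $A$ is independent of $y$ and Lipschitz in $x$. The function $f$ is Lipschitz in $(y,z)$ on bounded sets, uniformly in $(t,x)$.
\end{hyp}

Our last assumption describes the games that we consider.

\begin{hyp}\label{Agame}
The functions $b$ and $L^i$ are continuous, and there is a continuous Nash map, $\hat\alpha$. For some $C>0$,
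\[
|b|\le C(1+|\alpha|),\qquad|L^i|\le C(1+|\alpha|^2),\qquad|\hat\alpha|\le C(1+|z|),\qquad\sum_iL^i\ge-C,
\]
and $L^i(x,\alpha)\le C$ whenever $\alpha^i=0$.
\end{hyp}

Under this assumption, \eqref{gamef} satisfies Assumption \ref{Aone}. Indeed, by comparing $\hat\alpha^i$ with the control $0$, and then by adding the functions in \eqref{gamef}, we get
\[
f^i\le C+C|z^i|(1+|z|)\qquad\text{and}\qquad-\sum_if^i\le C+C\Big|\sum_iz^i\Big|(1+|z|).
\]
Because $|e^Tz|\le1+|e^Tz|\,|z|$ for $|e|\le1$, these inequalities give \eqref{one} with $n=N+1$. Here, $e_1,\dots,e_N$ are the coordinate vectors divided by $\sqrt N$, and $e_{N+1}=-(e_1+\dots+e_N)$.

Finally, we examine \eqref{example}. Each $L^i$ is strictly convex in $\alpha^i$, so the Nash map is determined by
\[
\alpha^i+\sum_{j\ne i}\Theta_{ij}\alpha^j=-z^i.
\]
The scalar product of the left-hand side with $\alpha$ is $\frac12|\alpha|^2+\sum_i(L^i-V^i)\ge\frac12|\alpha|^2$. Hence, $\hat\alpha$ is a linear bijection, and Assumption \ref{Agame} holds.

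In contrast, \eqref{tri} can fail for every linear change of the unknown. Let $N=2$, $d\ge2$, $\theta\neq0$, and
\[
L^1=\tfrac12|\alpha^1|^2+\theta\alpha^1_1\alpha^2_1,\qquad L^2=\tfrac12|\alpha^2|^2-\theta\alpha^1_1\alpha^2_1.
\]
Because $f$ is homogeneous of degree $2$, the case $i=1$ of \eqref{tri} would give $a\in\Rr^2\setminus\{0\}$ such that $a\cdot f=0$ whenever $a^Tz=0$. On that set, $a\cdot f=a\cdot L(\hat\alpha)$. Take both controls parallel to the first or to the second axis, and let $\vartheta=\theta$ or $\vartheta=0$, respectively. The controls with components $p=a_2+\vartheta a_1$ and $q=\vartheta a_2-a_1$ satisfy $a^Tz=0$, and
\[
2a\cdot L=a_1p^2+a_2q^2+2\vartheta(a_1-a_2)pq.
\]
For $\vartheta=0$, this is $a_1a_2(a_1+a_2)$. Thus, $a$ is a multiple of $(1,0)$, $(0,1)$, or $(1,-1)$. For these three vectors and $\vartheta=\theta$, we get $-\theta^2$, $-\theta^2$, and $-4\theta^3$. Therefore, no such $a$ exists.

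\section{Preliminary estimates}\label{prelim}

In Sections \ref{prelim}--\ref{impreg}, we replace $t$ with $T-t$. Accordingly, \eqref{sys} becomes $\Ll u=f$ with $u(0,\cdot)=g$, where $\Ll=\partial_t-A:D^2$.

\subsection{Maximum principle}

\begin{proposition}\label{maxp}
Let Assumptions \ref{Aell}--\ref{Aone} hold. There is $M\ge1$, depending only on $K$, $T$, $c_0$, and $\|g\|_{L^\infty}$, such that $|u|\le M$ for every solution of Problem \ref{P1}.
\end{proposition}

\begin{proof}
Let $\mu(t)=\|u(t)\|_{L^\infty}$ and $\varphi=e_k\cdot u$. By \eqref{one}, $\Ll\varphi-b_k\cdot D\varphi\le K(1+\mu)$, where $b_k=K|Du|D\varphi/|D\varphi|$ and $b_k=0$ if $D\varphi=0$. The drift $b_k$ is bounded. The maximum principle for bounded strong subsolutions and \eqref{span} give
\[
c_0\mu(t)\le\|g\|_{L^\infty}+K\int_0^t(1+\mu(s))\,ds.
\]
We conclude with Gronwall's inequality.
\end{proof}

\subsection{First-order estimates}

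Next, we build a function whose equation controls the full gradient. The construction is that of \cite{BF}, with one change. We use one variable for each direction $e_k$ and make the function increasing in every variable, so that one-sided bounds suffice.

\begin{lemma}\label{hlem}
For $K\ge1$, there is a smooth function $h>0$ on $\Rr^n$, depending only on $K$, $\lambda$, and $n$, with partial derivatives $h_k>0$, such that
\begin{equation}\label{hineq}
K\sum_kh_k(w)\Big(|\xi_k|\,|\xi|+\sum_{l<k}|\xi_l|^2\Big)-\sum_{k,l}h_{kl}(w)\,A\xi_k\cdot\xi_l\le-2|\xi|^2
\end{equation}
for all $w\in[0,1]^n$, all $\xi=(\xi_1,\dots,\xi_n)\in(\Rr^d)^n$, and all symmetric $A\ge\lambda I$.
\end{lemma}

\begin{proof}
For $\gamma_k>0$ to be fixed below, we set
\[
E_k=e^{\gamma_kw_k},\qquad F_{n+1}=0,\qquad F_k=\exp(E_k+F_{k+1}),\qquad\Pi_k=F_1\cdots F_k,
\]
and $h=F_1$. Then, $1\le\Pi_1\le\dots\le\Pi_n$ and $h_k=\Pi_k\gamma_kE_k$. Let $\zeta_{n+1}=0$ and
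\[
\zeta_k=\sum_l\partial_l(E_k+F_{k+1})\,\xi_l=\gamma_kE_k\xi_k+F_{k+1}\zeta_{k+1}.
\]
By differentiating the recursion for $F_k$ twice, we obtain
\[
\sum_{k,l}h_{kl}A\xi_k\cdot\xi_l=\sum_k\Pi_k\big(A\zeta_k\cdot\zeta_k+\gamma_k^2E_kA\xi_k\cdot\xi_k\big)\ge\lambda\sum_k\Pi_k\big(|\zeta_k|^2+\gamma_k^2|\xi_k|^2\big).
\]
Moreover, $h_k\xi_k=\Pi_k\zeta_k-\Pi_{k+1}\zeta_{k+1}$. Hence,
\[
K|\xi|\sum_kh_k|\xi_k|\le2K|\xi|\sum_k\Pi_k|\zeta_k|\le\lambda\sum_k\Pi_k|\zeta_k|^2+\frac{nK^2}{\lambda}\Pi_n|\xi|^2.
\]
Therefore, the left-hand side of \eqref{hineq} is at most
\[
\sum_l\Pi_l|\xi_l|^2\Big(\frac{nK^2}{\lambda}\frac{\Pi_n}{\Pi_l}+K\sum_{k>l}\frac{h_k}{\Pi_l}-\lambda\gamma_l^2\Big).
\]
On $[0,1]^n$, the quotients in the $l$-th parenthesis are bounded in terms of $\gamma_{l+1},\dots,\gamma_n$ only. We choose $\gamma_n,\gamma_{n-1},\dots,\gamma_1$, in this order, so that each parenthesis is at most $-2$.
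\end{proof}

\begin{corollary}\label{Hcor}
Let Assumption \ref{Aone} hold and let $M\ge1$. There are a smooth function $H$ on $\Rr^N$ and a constant $C_1\ge1$, depending only on $K$, $M$, $\lambda$, and the vectors $e_k$, such that $0\le H\le C_1$, $|DH|\le C_1$, and
\begin{equation}\label{Hineq}
DH(y)\cdot f(t,x,y,z)+K|DH(y)^Tz|\,|z|-\sum_{i,j}H_{ij}(y)\,Az^i\cdot z^j\le C_1-|z|^2
\end{equation}
whenever $|y|\le M$ and $A\ge\lambda I$ is symmetric.
\end{corollary}

\begin{proof}
Let $h$ be given by Lemma \ref{hlem} for the constant $4MK/c_0$. We set $w_k=(M+e_k\cdot y)/(2M)$ and $\xi_k=e_k^Tz/(2M)$, so that $|z|\le2M|\xi|/c_0$. By \eqref{one}, the first two terms of \eqref{Hineq} for the function $h(w(y))$ add up to at most
\[
2K|z|\sum_kh_k|\xi_k|+C\le\frac{4MK}{c_0}\sum_kh_k|\xi_k|\,|\xi|+C.
\]
Thus, \eqref{Hineq} holds for $H=2M^2c_0^{-2}h(w(y))$.
\end{proof}

\section{Lower bounds and H\"older continuity}\label{lower}

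In this section, $A=A(t,x)$ is only measurable and symmetric, with $\lambda I\le A\le\lambda^{-1}I$. We treat two operators at once:
\begin{itemize}
\item[(N)] $\Ll=\partial_t-A:D^2$. A function is admissible if it is bounded and locally in $W^{2,1}_{d+1}$.
\item[(D)] $\Ll=\partial_t-\div(AD\,\cdot)$. A function $u$ is admissible if it is bounded, $Du\in L^2_{\rm loc}$, and $\Ll u\in L^1_{\rm loc}$.
\end{itemize}
If $u$ is admissible and $F$ is $C^2$ near its range, then $F(u)$ is admissible and
\begin{equation}\label{chain}
\Ll F(u)=DF(u)\cdot\Ll u-\sum_{i,j}F_{ij}(u)\,ADu^i\cdot Du^j.
\end{equation}
In case (D), we verify this by mollifying the equation in $(t,x)$ and passing to the limit.

Let $Q_r=(-r^2,0)\times B_r$ and $Q^-=(-\frac5{16},-\frac14)\times B_{1/4}$. We use the weak Harnack inequality; see \cite{KS} for (N), \cite{Tru} for (D), and \cite[Chapters VI and VII]{Lie}. There are $\nu>0$ and $C_2\ge1$, depending only on $d$ and $\lambda$, such that every admissible $\Psi\ge0$ with $\Ll\Psi\ge0$ in $Q_1$ satisfies
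\begin{equation}\label{wh}
\Big(\frac1{|Q^-|}\int_{Q^-}\Psi^\nu\Big)^{1/\nu}\le C_2\essinf_{Q_{1/4}}\Psi.
\end{equation}

Given $K\ge1$, we take $h$ from Lemma \ref{hlem} and define
\[
\Lambda=\max_{[0,1]^n}h,\qquad\epsilon_1=\Big(\max_{[0,1]^n}\sum_kh_k\Big)^{-1}.
\]
The following proposition is our version of the estimate in \cite{EG}.

\begin{proposition}\label{key}
There is $\kappa\in(0,\frac12)$, depending only on $K$, $\lambda$, and $n$, with the following property. Let $v:Q_1\to[0,1]^n$ be admissible and satisfy
\begin{equation}\label{v1}
\Ll v_k\ge-K\Big(|Dv_k|\,|Dv|+\sum_{l<k}|Dv_l|^2\Big)-\epsilon_1(1+|Dv|^2)\qquad\text{for all }k.
\end{equation}
Suppose that, for one index $k$ and some $\delta>0$,
\begin{equation}\label{v2}
\Ll v_k\ge-K|Dv_k|\,|Dv|-\delta(1+|Dv|^2).
\end{equation}
Then, with $\mathbf 1=(1,\dots,1)$, the function
\[
\Psi=(v_k+\delta)^\kappa\,\Phi,\qquad\Phi=\Lambda+1-h(\mathbf 1-v)+2(1+t),
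\]
satisfies $\Ll\Psi\ge0$ in $Q_1$.
\end{proposition}

\begin{proof}
By \eqref{chain}, \eqref{v1}, and \eqref{hineq}, $\Ll h(\mathbf 1-v)\le1-|Dv|^2$. Hence,
\[
1\le\Phi\le\Lambda+3,\qquad|D\Phi|\le\epsilon_1^{-1}|Dv|,\qquad\Ll\Phi\ge1+|Dv|^2.
\]
Let $\varphi=v_k+\delta$ and $p=|D\varphi|/\varphi$. For $0<\kappa<\frac12$, \eqref{chain} gives
\[
\frac{\Ll\Psi}{\varphi^\kappa}=\kappa\Phi\frac{\Ll\varphi}{\varphi}+\kappa(1-\kappa)\Phi\frac{AD\varphi\cdot D\varphi}{\varphi^2}-2\kappa\frac{AD\varphi\cdot D\Phi}{\varphi}+\Ll\Phi.
\]
Because $\varphi\ge\delta$, \eqref{v2} yields $\Ll\varphi/\varphi\ge-Kp|Dv|-(1+|Dv|^2)$. With $C_3=K(\Lambda+3)+2/(\lambda\epsilon_1)$, we get
\begin{align*}
\frac{\Ll\Psi}{\varphi^\kappa}&\ge\frac{\kappa\lambda}2p^2-\kappa C_3p|Dv|+\big(1-\kappa(\Lambda+3)\big)(1+|Dv|^2)\\
&\ge\Big(1-\kappa\Big(\Lambda+3+\frac{C_3^2}{2\lambda}\Big)\Big)(1+|Dv|^2).
\end{align*}
We choose $\kappa$ so that the last expression vanishes.
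\end{proof}

\begin{corollary}\label{growth}
There is $\eta\in(0,1)$, depending only on $K$, $\lambda$, $n$, and $d$, such that the following holds in the setting of Proposition \ref{key}. If $v_k\ge\ell\ge0$ on a subset of $Q^-$ with measure at least $|Q^-|/n$, then $v_k\ge\eta\ell-\delta$ almost everywhere in $Q_{1/4}$.
\end{corollary}

\begin{proof}
By \eqref{wh}, $n^{-1/\nu}\ell^\kappa\le C_2(\Lambda+3)(v_k+\delta)^\kappa$ almost everywhere in $Q_{1/4}$.
\end{proof}

Now, we prove the H\"older estimate. Let $e_1,\dots,e_n$ span $\Rr^N$, with $|e_k|\le1$. Suppose that the indices are divided into consecutive blocks, $I_1,\dots,I_J$, such that $\sum_{k\in I_j}e_k=0$ for each $j$. We write $l\prec k$ if $l$ is in an earlier block than $k$. Note that \eqref{span} still holds.

\begin{theorem}\label{holder}
Let $K,M\ge1$. There are $\epsilon_0,\beta\in(0,1)$ and $C>0$, depending only on $K$, $M$, $\lambda$, $d$, and the family $(e_k)$, with the following property. Let $u$ be admissible in $Q_1$, with $|u|\le M$. Suppose that, for some $K_0>0$ and all $k$,
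\begin{equation}\label{block}
e_k\cdot\Ll u\le K|e_k^TDu|\,|Du|+K\sum_{l\prec k}|e_l^TDu|^2+\epsilon_0|Du|^2+K_0.
\end{equation}
Then, $\essosc_{Q_r}u\le C(1+K_0)r^\beta$ for $0<r\le1$.
\end{theorem}

Assumption \ref{Aone} corresponds to a single block. Condition \eqref{tri} corresponds to $N$ blocks, each formed by a coordinate vector and its opposite; subquadratic terms are allowed because $\epsilon_0$ does not depend on $K_0$.

\begin{proof}
We define
\[
m_k(r)=\esssup_{Q_r}e_k\cdot u,\qquad\omega_j(r)=\sum_{k\in I_j}m_k(r),\qquad\omega(r)=\sum_j\omega_j(r)\le nM.
\]
In $Q_r$, the functions $m_k-e_k\cdot u$ with $k\in I_j$ are nonnegative and add up to $\omega_j$. Thus, by \eqref{span}, $\essosc_{Q_r}u\le\omega(r)/c_0$.

Let $K_1=4nMK/c_0^2$. Let $\epsilon_1$ and $\eta$ be the preceding constants for $K_1$, and let $\Gamma=\max\{1,K_1/\epsilon_1\}$. We fix $r\le1$ and set
\[
\sigma=\epsilon_0\omega(r)+K_0r^2,\qquad\rho_0=\Gamma\sigma,\qquad\rho_j=\rho_0+\omega_1(r)+\dots+\omega_j(r).
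\]
We claim that
\begin{equation}\label{decay}
\omega_j(r/4)\le\Big(1-\frac\eta n\Big)\omega_j(r)+2K_1\rho_{j-1},\qquad1\le j\le J.
\end{equation}
This is clear if $\omega(r)\le\rho_0$. Thus, we assume that $\rho_0<\omega(r)$, so that $\rho_J\le2\omega(r)$. For $k\in I_j$, let
\[
v_k(t,x)=\frac{m_k(r)-e_k\cdot u(r^2t,rx)}{\rho_j}\in[0,1],\qquad(t,x)\in Q_1.
\]
Then, $r|e_k^TDu|=\rho_j|Dv_k|$ and $r|Du|\le2\omega(r)|Dv|/c_0$. We multiply \eqref{block} by $r^2/\rho_j$ and use $\omega(r)\le nM$. For the rescaled operator, which has the same $\lambda$, we obtain
\[
\Ll v_k\ge-K_1\Big(|Dv_k|\,|Dv|+\frac{\rho_{j-1}}{\rho_j}\sum_{l\prec k}|Dv_l|^2+\frac{\sigma}{\rho_j}(1+|Dv|^2)\Big).
\]
Because $\sigma/\rho_j\le1/\Gamma$, \eqref{v1} holds with the constant $K_1$. Because $\sigma\le\rho_{j-1}$, \eqref{v2} holds for every $k\in I_j$ with $\delta=2K_1\rho_{j-1}/\rho_j$.

Next, $\sum_{k\in I_j}v_k=\omega_j(r)/\rho_j$. Hence, for some $k\in I_j$, we have $v_k\ge\omega_j(r)/(n\rho_j)$ on a subset of $Q^-$ with measure at least $|Q^-|/n$. For this $k$, Corollary \ref{growth} gives
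\[
m_k(r)-m_k(r/4)\ge\frac\eta n\,\omega_j(r)-2K_1\rho_{j-1}.
\]
The other $m_l$ are nondecreasing in $r$, so \eqref{decay} follows.

Finally, let $\theta=\eta/(16nK_1)$ and $\Omega=\sum_j\theta^j\omega_j$. We have $\sum_j\theta^j\sum_{l<j}\omega_l\le2\theta\Omega$, $\sum_j\theta^j\le1$, and $\omega\le\theta^{-J}\Omega$. Therefore, \eqref{decay} implies
\[
\Omega(r/4)\le\Big(1-\frac{3\eta}{4n}+2K_1\Gamma\theta^{-J}\epsilon_0\Big)\Omega(r)+2K_1\Gamma K_0r^2.
\]
We choose $\epsilon_0$ so that the parenthesis equals $1-\eta/(2n)$, and we write this number as $4^{-\beta}$. Then, $\beta\le\frac12$, and iteration gives $\Omega(r)\le C(1+K_0)r^\beta$.
\end{proof}

\section{Improved regularity}\label{impreg}

We return to solutions of Problem \ref{P1}. First, we bound the gradient for a general matrix $A$. Then, we use a second weighted product to get a bound that does not involve the dimension.

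\subsection{Gradient bounds}

\begin{proposition}\label{grad}
Let Assumptions \ref{Aell}--\ref{Aone} hold and let $p<\infty$. For every solution of Problem \ref{P1},
\[
\|Du\|_{L^\infty}+\sup_{x}\|u\|_{W^{2,1}_p((0,T)\times B_1(x))}\le C.
\]
The constant depends only on $p$, $d$, $T$, $\lambda$, $K$, the vectors $e_k$, $\|g\|_{W^{2,\infty}}$, and the modulus of continuity of $A$ on $\{|y|\le M\}$.
\end{proposition}

\begin{proof}
For $t<0$, we extend $u$ by $g$ and the coefficient matrix by $A(0,x,g(x))$. By Proposition \ref{maxp}, the extension satisfies \eqref{block} with a single block and $K_0\le C$. Hence, by Theorem \ref{holder},
\[
|u(t,x)-u(t',x')|\le C\big(|x-x'|+|t-t'|^{1/2}\big)^\beta.
\]
In particular, we control the modulus of continuity of $A(t,x,u(t,x))$.

Let $G=1+\|Du\|_{L^\infty}$. By \eqref{quad}, $|\Ll u|\le CG^2$. The local $L^p$ estimates \cite[Chapter IV]{LSU} bound $u$ in $W^{2,1}_p$ on unit cylinders by $C_pG^2$. We take $\sigma=1-\beta/2$ and $p$ large. Then, by the Sobolev embedding, the $C^\sigma$ seminorm of $Du(t,\cdot)$ on unit balls is at most $CG^2$. Comparing $Du$ with difference quotients of step $\rho\in(0,1]$, we get
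\[
G\le C\rho^{\beta-1}+C\rho^\sigma G^2.
\]
We choose $\rho=G^{-\theta}$ with $1/\sigma<\theta<1/(1-\beta)$. Both powers of $G$ on the right-hand side are then smaller than $1$. Thus, $G\le C$, and the $W^{2,1}_p$ bound follows.
\end{proof}

\subsection{Bounds independent of the dimension}

In this subsection, $A=I$, Assumptions \ref{Adata} and \ref{Aone} hold, $u$ solves Problem \ref{P1}, and $S_\tau=e^{\tau\Delta}$. All constants depend only on $K$, the vectors $e_k$, and the bound $M$ in Proposition \ref{maxp}.

By \eqref{Hineq}, $\Ll H(u)\le C_1-|Du|^2$. Hence, Duhamel's formula gives
\begin{equation}\label{energy}
\int_0^rS_s\big(|Du(t-s)|^2\big)\,ds\le2C_1\qquad\text{for }r\le\min\{t,1\}.
\end{equation}
The next proposition is the analogue of Proposition \ref{key} for large exponents.

\begin{proposition}\label{large}
There are $q>2$ and $C>0$ such that, for all $\bar y\in\Rr^N$ and $0\le t'\le t\le T$ with $t-t'\le1$,
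\[
|u(t)-\bar y|^q\le CS_{t-t'}\big(|u(t')-\bar y|^q\big)+C(t-t')^q.
\]
\end{proposition}

\begin{proof}
Let $\varphi=e_k\cdot(u-\bar y)-K(1+M)(t-t')$, so that $\Ll\varphi\le K|D\varphi|\,|Du|$. We set
\[
\sigma=\frac1{4C_1^2},\qquad q=2+\frac{K^2}{2\sigma},\qquad\Psi=\varphi_+^q\,e^{q\sigma H(u)}.
\]
Where $\varphi>0$, we have $\Psi=e^{q\phi}$ with $\phi=\log\varphi+\sigma H(u)$. Using $D\log\varphi=D\phi-\sigma D(H(u))$ and \eqref{Hineq}, we find that
\begin{align*}
\Ll\phi&\le K|D\log\varphi|\,|Du|+|D\log\varphi|^2+\sigma\Ll H(u)\\
&\le K|D\phi|\,|Du|+2|D\phi|^2+\sigma C_1-\frac\sigma2|Du|^2\le q|D\phi|^2+\sigma C_1.
\end{align*}
Thus, $\Ll\Psi=q\Psi(\Ll\phi-q|D\phi|^2)\le q\sigma C_1\Psi$ on $\{\varphi>0\}$. Because $q>2$, \eqref{chain} gives $\Ll\Psi=0$ on $\{\varphi\le0\}$. By comparison, $\Psi(t)\le CS_{t-t'}\Psi(t')$. We conclude by taking the maximum over $k$ and using \eqref{span}.
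\end{proof}

\begin{proof}[Proof of Theorem \ref{dimfree}]
We use two standard properties of the heat semigroup, which hold in every dimension:
\begin{equation}\label{gauss}
|DS_\tau\psi|^2\le\frac{S_\tau(|\psi|^2)}{2\tau},\qquad S_\tau(|\psi|^2)-|S_\tau\psi|^2\le2\tau S_\tau(|D\psi|^2).
\end{equation}
The second is the Gaussian Poincar\'e inequality.

Let $G=\sup_{t,x}\min\{1,\sqrt t\}\,|Du(t,x)|$, which is finite. We may assume that $G\ge2$. We choose $(t,x)$ such that $\sqrt r\,|Du(t,x)|\ge G/2$, where $r=\min\{t,1\}$. By \eqref{quad}, $|f|\le CG^2/r$ at all times in $[t-r/2,t]$. Let $\tau=\epsilon^2r/G^2$ with $0<\epsilon\le1$. For every $\bar y\in\Rr^N$, Duhamel's formula and \eqref{gauss} give
\[
\frac12\le\frac{\sqrt r}G|Du(t,x)|\le\frac1\epsilon\Big(S_\tau\big(|u(t-\tau)-\bar y|^2\big)(x)\Big)^{1/2}+C\epsilon.
\]
We fix $\epsilon$ so that $C\epsilon\le\frac14$. Then, by Jensen's inequality,
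\begin{equation}\label{osc}
S_\tau\big(|u(t-\tau)-\bar y|^q\big)(x)\ge(\epsilon/4)^q\qquad\text{for all }\bar y\in\Rr^N.
\end{equation}

Now, as in the theory of harmonic maps \cite{GH}, we select a scale with small energy. Because $r/G\ge G\tau$, \eqref{energy} provides $s\in[\tau,r/G]$ such that
\[
s\,S_s\big(|Du(t-s)|^2\big)(x)\le\frac{2C_1}{\log G}.
\]
Let $\bar y=(S_su(t-s))(x)$. We apply Proposition \ref{large} between the times $t-s$ and $t-\tau$. Using $|u-\bar y|\le2M$ and \eqref{gauss}, we obtain
\[
S_\tau\big(|u(t-\tau)-\bar y|^q\big)(x)\le CS_s\big(|u(t-s)-\bar y|^2\big)(x)+Cs^q\le\frac C{\log G}.
\]
Together with \eqref{osc}, this bounds $G$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{final}

We prove existence by a fixed-point argument and uniqueness by a change of measure.

\begin{proposition}\label{exist}
Under Assumptions \ref{Aell}--\ref{Aone}, Problem \ref{P1} has a solution.
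\end{proposition}

\begin{proof}
We keep the reversed time. Let $\chi\in C_c^\infty((-1,1)^d)$ satisfy $0\le\chi\le1$ and $\chi=1$ near $0$, and let $\chi_R=\chi(\cdot/R)$ for $R\ge1$. We extend
\[
A_R=\chi_RA+(1-\chi_R)I,\qquad f_R=\chi_Rf,\qquad g_R=\chi_Rg
\]
from $[-R,R]^d$ periodically in $x$. The data $(A_R,\tau f_R,\tau g_R)$ satisfy Assumptions \ref{Aell}--\ref{Aone} uniformly in $R\ge1$ and $\tau\in[0,1]$.

Let $\mathcal X$ be the Banach space of periodic functions $v\in C^{1/4}([0,T]\times\Rr^d;\Rr^N)$ with continuous gradient in $x$. For $v\in\mathcal X$, let $u=\mathcal Tv$ be the periodic solution of
\[
u_t-A_R(t,x,v):D^2u=f_R(t,x,v,Dv),\qquad u(0,\cdot)=g_R.
\]
By the linear theory \cite[Chapter IV]{LSU}, $\mathcal T$ maps bounded subsets of $\mathcal X$ to bounded subsets of $W^{2,1}_p$ for every finite $p$. For large $p$, the latter space is compactly embedded in $\mathcal X$. Hence, $\mathcal T$ is compact. It is also continuous, by dominated convergence and uniqueness for the linear problem.

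If $u=\tau\mathcal Tu$, then $u$ solves Problem \ref{P1} with the data $(A_R,\tau f_R,\tau g_R)$. Propositions \ref{maxp} and \ref{grad} bound all these functions in $\mathcal X$. Thus, Schaefer's theorem gives a fixed point, $u_R$.

These bounds do not depend on $R$. Along a subsequence, $u_R$ and $Du_R$ converge locally uniformly, and $u_R$ converges weakly in $W^{2,1}_p$ on bounded sets. The limit solves Problem \ref{P1}.
\end{proof}

From now on, we use the original direction of time.

\begin{proposition}\label{unique}
Let Assumptions \ref{Aell}--\ref{Alip} hold and let $u$ solve Problem \ref{P1}. Then, $(u(t,X_t),Du(t,X_t))$ is the only solution of \eqref{bsde} with bounded $Y$.
\end{proposition}

\begin{proof}
This pair solves \eqref{bsde} by the It\^o--Krylov formula \cite[Section 2.10]{Kry}. Let $(Y,Z)$ be any solution with $|Y|\le M$. We write $\bar Y=Y-u(t,X)$, $\bar Z=Z-Du(t,X)$, and
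\[
\bar f=f(t,X,Y,Z)-f(t,X,u,Du).
\]
By It\^o's formula and \eqref{Hineq}, the drift of $H(Y)$ is at least $|Z|^2-C_1$. After localization, we get
\begin{equation}\label{bmo}
\Ee\Big[\int_\tau^T|Z|^2dt\,\Big|\,\Ff_\tau\Big]\le C\qquad\text{for every stopping time }\tau\le T.
\end{equation}

Suppose that $\bar Y_{t_1}=0$ for some $t_1\in(0,T]$. First, we show that $\bar Y$ is small shortly before $t_1$. We fix $k$ and set $b_k=K|Z|\,e_k^T\bar Z/|e_k^T\bar Z|$, with $b_k=0$ if $e_k^T\bar Z=0$. Because $Du$ is bounded, \eqref{one} gives
\[
e_k\cdot\bar f\le e_k^T\bar Z\cdot b_k+C(1+|Z|).
\]
By \eqref{bmo}, $\int(2A)^{-1/2}b_k\cdot dW$ is a BMO martingale. Therefore, its stochastic exponential defines an equivalent probability measure under which $X$ has drift $b_k$, and \eqref{bmo} remains valid under this measure with a larger constant \cite[Theorems 2.3 and 3.6]{Kaz}. Let $\Ee^k$ be the corresponding expectation. Under the new measure, the drift of $e_k\cdot\bar Y$ is at least $-C(1+|Z|)$. Hence, for $t\le t_1$,
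\[
e_k\cdot\bar Y_t\le C\,\Ee^k\Big[\int_t^{t_1}(1+|Z|)\,ds\,\Big|\,\Ff_t\Big]\le C\sqrt{t_1-t}.
\]
By \eqref{span}, $|\bar Y_t|\le C\sqrt{t_1-t}$, where $C$ does not depend on $t_1$.

Next, we use a small-data argument, as in \cite{Tev}. Assumption \ref{Alip} where $|\bar Z|\le1$, and \eqref{quad} where $|\bar Z|>1$, give
\[
|\bar f|\le C_4\big(|\bar Y|+|\bar Z|+|\bar Z|^2\big).
\]
There is $\delta>0$, independent of $t_1$, such that $2C_4|\bar Y_t|\le\lambda$ for $t_1-\delta\le t\le t_1$. For these times, It\^o's formula and Young's inequality yield
\[
\Ee|\bar Y_t|^2+2\lambda\Ee\int_t^{t_1}|\bar Z|^2ds\le2\Ee\int_t^{t_1}|\bar Y|\,|\bar f|\,ds\le\Ee\int_t^{t_1}\big(2\lambda|\bar Z|^2+C|\bar Y|^2\big)ds.
\]
By Gronwall's inequality, $\bar Y$ vanishes at these times. Starting from $t_1=T$, we reach $t=0$ in finitely many steps. Thus, $\bar Y=0$ and, consequently, $\bar Z=0$.
\end{proof}

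We can now complete the proofs of our results.

\begin{proof}[Proof of Theorem \ref{main}]
Proposition \ref{exist} gives a solution. Both $u$ and $Du$ are H\"older continuous. Hence, if $A$ and $f$ are smooth, repeated use of the interior Schauder estimates shows that $u$ is smooth for $t<T$. Under Assumption \ref{Alip}, Proposition \ref{unique} gives uniqueness for \eqref{bsde}. Applying it with an arbitrary initial time and initial point, we see that $u$ is unique.
\end{proof}

\begin{proof}[Proof of Corollary \ref{nash}]
By Section \ref{assp}, Theorem \ref{main} applies to \eqref{gamef} with $A=I$. Let $u$ be a solution. The feedback $\hat\alpha(x,Du(t,x))$ is bounded and continuous. For any bounded controls, the It\^o--Krylov formula gives
\[
\mathcal J^i(\alpha)-u^i(0,X_0)=\Ee^\alpha\int_0^T\big(L^i(X,\alpha)+Du^i\cdot b(X,\alpha)-f^i(X,Du)\big)\,dt.
\]
If the other players use the feedback, the integrand is nonnegative by the definition of the Nash map. It vanishes if player $i$ also uses the feedback. Therefore, no player gains by deviating.
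\end{proof}

\begin{thebibliography}{99}

\bibitem{BeBF} L. Beck, M. Bul\'i\v cek, and J. Frehse. Old and new results in regularity theory for diagonal elliptic systems via blowup techniques. \emph{J. Differential Equations}, 259:6528--6572, 2015.

\bibitem{BBF} A. Bensoussan, M. Bul\'i\v cek, and J. Frehse. Existence and compactness for weak solutions to Bellman systems with critical growth. \emph{Discrete Contin. Dyn. Syst. Ser. B}, 17:1729--1750, 2012.

\bibitem{BF} A. Bensoussan and J. Frehse. Smooth solutions of systems of quasilinear parabolic equations. \emph{ESAIM Control Optim. Calc. Var.}, 8:169--193, 2002.

\bibitem{BFV} A. Bensoussan, J. Frehse, and J. Vogelgesang. Systems of Bellman equations to stochastic differential games with non-compact coupling. \emph{Discrete Contin. Dyn. Syst.}, 27:1375--1389, 2010.

\bibitem{BuF} M. Bul\'i\v cek and J. Frehse. On nonlinear elliptic Bellman systems for a class of stochastic differential games in arbitrary dimension. \emph{Math. Models Methods Appl. Sci.}, 21:215--240, 2011.

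\bibitem{Caf} L. A. Caffarelli. Regularity theorems for weak solutions of some nonlinear systems. \emph{Comm. Pure Appl. Math.}, 35:833--838, 1982.

\bibitem{CDY} K.-C. Chang, W.-Y. Ding, and R. Ye. Finite-time blow-up of the heat flow of harmonic maps from surfaces. \emph{J. Differential Geom.}, 36:507--515, 1992.

\bibitem{EG} D. Evangelista and D. A. Gomes. On the existence of solutions for stationary mean-field games with congestion. \emph{J. Dynam. Differential Equations}, 30:1365--1388, 2018.

\bibitem{FdR} C. Frei and G. dos Reis. A financial market with interacting investors: does an equilibrium exist? \emph{Math. Financ. Econ.}, 4:161--182, 2011.

\bibitem{GH} M. Giaquinta and S. Hildebrandt. A priori estimates for harmonic mappings. \emph{J. Reine Angew. Math.}, 336:124--164, 1982.

\bibitem{HR} J. Harter and A. Richou. A stability approach for solving multidimensional quadratic BSDEs. \emph{Electron. J. Probab.}, 24, 2019.

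\bibitem{HT} Y. Hu and S. Tang. Multi-dimensional backward stochastic differential equations of diagonally quadratic generators. \emph{Stochastic Process. Appl.}, 126:1066--1086, 2016.

\bibitem{J} J. Jackson. On quasilinear parabolic systems and FBSDEs of quadratic growth. \emph{Ann. Appl. Probab.}, 34, 2024.

\bibitem{JZ} J. Jackson and G. \v Zitkovi\'c. Existence and uniqueness for non-Markovian triangular quadratic BSDEs. \emph{SIAM J. Control Optim.}, 60, 2022.

\bibitem{Kaz} N. Kazamaki. \emph{Continuous Exponential Martingales and BMO}. Lecture Notes in Math. 1579, Springer, 1994.

\bibitem{Kry} N. V. Krylov. \emph{Controlled Diffusion Processes}. Springer, 1980.

\bibitem{KS} N. V. Krylov and M. V. Safonov. A property of the solutions of parabolic equations with measurable coefficients. \emph{Izv. Akad. Nauk SSSR Ser. Mat.}, 44:161--175, 1980.

\bibitem{LSU} O. A. Lady\v zenskaja, V. A. Solonnikov, and N. N. Ural'ceva. \emph{Linear and Quasilinear Equations of Parabolic Type}. Amer. Math. Soc., 1968.

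\bibitem{Lie} G. M. Lieberman. \emph{Second Order Parabolic Differential Equations}. World Scientific, 1996.

\bibitem{Peng} S. Peng. Open problems on backward stochastic differential equations. In \emph{Control of Distributed Parameter and Stochastic Systems}, pages 265--273. Kluwer, 1999.

\bibitem{Tev} R. Tevzadze. Solvability of backward stochastic differential equations with quadratic growth. \emph{Stochastic Process. Appl.}, 118:503--515, 2008.

\bibitem{Tru} N. S. Trudinger. Pointwise estimates and quasilinear parabolic equations. \emph{Comm. Pure Appl. Math.}, 21:205--226, 1968.

\bibitem{XZ} H. Xing and G. \v Zitkovi\'c. A class of globally solvable Markovian quadratic BSDE systems and applications. \emph{Ann. Probab.}, 46:491--550, 2018.

\end{thebibliography}

\end{document}
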